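# The Hyperclique and k-Clique Hypotheses Are False

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all fixed $k>h\ge3$, we count the $k$-cliques of an $N$-vertex $h$-uniform hypergraph in time $O(N^{k-\varepsilon})$ for some $\varepsilon>0$. For tetrahedra the time is $N^{3.82+o(1)}$. It follows that Max-$h$-SAT is solvable in time $O((2-\varepsilon_h)^n)$ at every clause density, and Max-3-SAT in time $O(1.94^n)$. For graphs and large $k$, we beat the exponent $\omega k/3$ of Nešetřil and Poljak, whatever the value of the matrix multiplication exponent $\omega$. The algorithms are deterministic. They encode a pair of sets by the sum of their indicator vectors and a check field, and subtract the false positives exactly.

## 1. Introduction

### Previous results

**Hypercliques.** A $k$-clique in an $h$-uniform hypergraph is a set of $k$ vertices all of whose $h$-subsets are edges. The *Hyperclique Hypothesis* of Lincoln, Vassilevska Williams and Williams [LVW18] states that, for $k>h\ge3$, detecting one requires time $N^{k-o(1)}$. As evidence, they showed that the direct analogue of Strassen's method fails. The best algorithms known to us save only polylogarithmic factors (see [AFS24]).

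**Cliques.** Nešetřil and Poljak [NP85] find $k$-cliques in graphs in time $N^{\omega k/3+o(1)}$ when $3\mid k$. Refinements for other $k$ [EG04] keep the coefficient $\omega/3$. The *$k$-Clique Hypothesis* states that this coefficient is optimal (see [ABV15]).

**Max-SAT.** Williams [Wil05] solved Max-2-SAT and Max-Cut in time $2^{\omega n/3+o(n)}$ and left open a $(2-\varepsilon)^n$ bound for Max-3-SAT. For dense instances, the best bounds known to us are $2^{n-n/\mathrm{polylog}\,n}$ for $h\le4$ [ACW16] and $2^{n-n^{1/O(h)}}$ in general [SSTT16].

The recent refutations of the Exponential Time Hypothesis [Cla26, Ope26] handle sparse instances. In particular, Max-3-SAT with $M$ clauses takes time $2^{O(M/\sqrt{\log M})}$ [Cro26]. This beats $2^n$ only for $M=O(n\sqrt{\log n})$, whereas $M$ can be $\Theta(n^3)$.

### New results

For $h\ge3$ put $\gamma_h=10^{-4(h-2)}$.

**Theorem 1.** Fix $k>h\ge3$. The $k$-cliques of an $N$-vertex $h$-uniform hypergraph can be counted in time $O(N^{k-\gamma_h\lfloor k/(h+1)\rfloor})$. For $h=3$ they can be counted in time $N^{k-0.18\lfloor k/4\rfloor+o(1)}$.

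**Theorem 2.** If $6000\mid k$, the $k$-cliques of an $N$-vertex graph can be counted in time $N^{(\omega/3-1/6000)k+o(1)}$. For every fixed $k$ the exponent is at most $(\omega/3-1/6000)k+6000$.

**Theorem 3.** Consider constraints of arity at most $h$ on $n$ Boolean variables, with positive integer weights of total $W$. The number of assignments attaining each total weight can be computed in time $\widetilde O(W)\cdot T_h$, where
$$T_2=2^{(\omega/3-1/6000)n+o(n)},\qquad T_3=O(1.94^n),\qquad T_h=O\big(2^{(1-\gamma_h/(h+1))n}\big)\ \ (h\ge4).$$

The appendix gives an independent result: the permanent of an integer matrix can be computed with $O(1.99^n)$ operations.

### The idea and its sources

Our method resembles the Vector Bin Packing algorithm of Lassota, Łukasiewicz and Polak [LŁP22]. That algorithm handles most items by fast linear algebra. It represents sets of the few remaining items by the *sum* of their indicator vectors, and appends a check field to control the false positives of that sum. Their check field, a cardinality counter, removes all false positives.

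We encode a few special bits in a similar way and leave the others to matrix multiplication. Our check field is deliberately too short to remove the false positives, so the encoding compresses. It does guarantee that every false positive arises from exchanging many bits between two variables. Such an exchange removes dependencies between factors, so the false positives can be counted quickly by grouping the factors differently.

Splitting a matrix into a low-rank part and tractable corrections is familiar from matrix rigidity [AW17]. Using different groupings for different terms was suggested to us by Curticapean's permanent algorithm [Cur26] and by the account of [Cla26] in [Cro26]. No theorem from these papers or from [LŁP22] is needed below.

## 2. Conventions and cited tools

The exponent $\omega\in[2,3]$ is taken over $\mathbb Q$. A bound $N^{c+o(1)}$ means $O(N^{c+\eta})$ for every fixed $\eta>0$. We use three published results.

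* **Strassen [Str69].** Two $T\times T$ matrices can be multiplied by a division-free circuit of size $O(T^{2.81})$.
* **Thin products [VXXZ24].** A $T\times T^{0.32}$ matrix and a $T^{0.32}\times T$ matrix can be multiplied with $T^{2+o(1)}$ operations.
* **Baur–Strassen [BS83].** A division-free circuit of size $S$ for a polynomial can be converted, in $O(S)$ steps, into one of size $O(S)$ for all its first partial derivatives.

We count arithmetic operations. Indexing and circuit construction add polylogarithmic factors. If table entries are $B$-bit integers, then $O(B+\log N)$-bit arithmetic suffices. For the circuits of Section 5, work modulo a sufficiently large power of two. For matrix products, clear the denominators of a fixed bilinear algorithm and apply it recursively.

Let $N=2^\ell$, and let $x=(x_1,\dots,x_m)$ with $x_t\in\{0,1\}^\ell$. The main object is
$$\Phi_{m,\ell}=\sum_x\prod_{t=1}^m A_t(x),\qquad\text{where $A_t$ does not depend on $x_t$.}$$
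Each $A_t$ is given as a table with $N^{m-1}$ entries.

## 3. The encoding

Let $\Omega$ be the set of bit strings of some fixed length. Assign to each $j\in[s]$ one or more pairs of bit positions, with all pairs disjoint. Identify $g\in\mathbb F_2^s$ with its support. Let $gx$ be obtained from $x\in\Omega$ by exchanging the two bits of every pair assigned to an element of $g$. This is a group action, and $g$ fixes at most a $2^{-|g|}$ fraction of $\Omega$.

Given a subspace $C\le\mathbb F_2^s$, we encode $x$ by its $C$-orbit. For example, let $x=(X,Y)$ be two subsets of $[s]$, and let $j$ exchange their $j$-th bits. Put $D=X\triangle Y$. The orbit is then specified by two fields:

* the integer vector $\mathbf 1_X+\mathbf 1_Y$;
* the check field $\mathbf 1_X|_D$ modulo $C|_D$.

**Lemma 4.** Let $L,R$ be functions from $\Omega$ to a commutative ring. For each orbit $O$ choose $x_O\in O$, and put
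$$\bar L(O)=\sum_{x\in O}L(x),\qquad \bar R(O)=\sum_{g\in C}R(gx_O).$$
Then
$$\sum_xL(x)R(x)=\sum_O\bar L(O)\bar R(O)-\sum_{g\in C\setminus\{0\}}\ \sum_xL(x)R(gx).\tag{1}$$
If $\sum_{g\in C\setminus\{0\}}2^{-|g|}\le1$, there are at most $2|\Omega|/|C|$ orbits.

*Proof.* For every $x\in O$ we have $\sum_{g\in C}R(gx)=\bar R(O)$. Hence
$$\sum_O\bar L(O)\bar R(O)=\sum_{g\in C}\sum_xL(x)R(gx).$$
Separating $g=0$ gives (1). By Burnside's lemma, the number of orbits is at most $\frac{|\Omega|}{|C|}\sum_{g\in C}2^{-|g|}$. ∎

We call the sum over orbits in (1) the *main term*, and the terms with $g\ne0$ the *corrections*. Each of $\bar L(O)$ and $\bar R(O)$ has at most $|C|$ summands.

We choose $C$ by the usual Gilbert–Varshamov argument.

**Lemma 5.** Let $\varphi:\mathbb F_2^s\to[0,1]$ have $\varphi(0)=1$ and mean $\mu$, and suppose $2^r\mu\le1$. In $2^s\,\mathrm{poly}(s)$ operations one can find an $r$-dimensional subspace $C$ with
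$$\sum_{g\in C\setminus\{0\}}\varphi(g)\le(2^r-1)\mu.$$
In particular, if $r\le s/6$, one can find such a subspace whose nonzero elements all have weight at least $s/4$.

*Proof.* Suppose the current subspace has dimension $i<r$. Its cosets have average $\varphi$-mass $2^i\mu<1$. The lightest coset therefore has mass at most $2^i\mu$ and does not contain $0$. Adjoin it and repeat. Summing over $i$ gives the bound.

For the last claim, let $\varphi$ be the indicator of $|g|<s/4$. With $H$ the binary entropy, $\mu\le2^{(H(1/4)-1)s}\le2^{-s/6}$. The mass of $C\setminus\{0\}$ is then an integer smaller than $1$. ∎

In every application, finding $C$ and listing the orbits of the movable bits costs less than the claimed bound.

## 4. Tetrahedra

**Proposition 6.** $\Phi_{4,\ell}$ can be computed with $N^{3.82+o(1)}$ operations.

*Proof.* Put $s=\lceil0.435\ell\rceil$ and $r=\lfloor0.18\ell\rfloor$. Since $\log_2(4/3)>0.415$, for large $\ell$ we have
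$$(3/4)^s\le2^{-r},\qquad r\le0.32(\ell-s).\tag{2}$$
Call the first $s$ bits of each $x_t$ *active*. Write $p_t$ for the other $\ell-s$ bits, and put $p=(p_1,\dots,p_4)$.

**Thin sums.** Let $t\ne t'$. Suppose we have at most $2^r$ pairs of functions $F_i(p),F_i'(p)$, where no $F_i$ depends on $p_t$ and no $F_i'$ depends on $p_{t'}$. Then $\sum_iF_iF_i'$ can be tabulated at a cost of $N^{o(1)}$ per entry.

To see this, fix the other two blocks of $p$. The table becomes a matrix product with rows indexed by $p_{t'}$, columns indexed by $p_t$, and inner index $i$. It is a thin product by (2).

**The code.** Write $g\in\mathbb F_2^{2s}$ as $(J,K)$ with $J,K\subseteq[s]$. Let $g$ exchange $x_1|_J$ with $x_3|_J$, and $x_2|_K$ with $x_4|_K$. Put
$$\varphi(J,K)=2^{-\min(|J|,r)-\min(|K|,r)}.$$
The mean of $2^{-|J|}$ is $(3/4)^s$. Hence the mean of $\varphi$ is at most $((3/4)^s+2^{-r})^2\le4\cdot2^{-2r}$. Lemma 5 gives a subspace $C$ of dimension $r$ with
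$$\sum_{g\in C\setminus\{0\}}2^{-|g|}\le\sum_{g\in C\setminus\{0\}}\varphi(g)\le4\cdot2^{-r}\le1.\tag{3}$$
Apply Lemma 4 with $L=A_1A_2$ and $R=A_3A_4$.

**Main term.** An orbit consists of an orbit of the active bits together with a value of $p$. Fix the former. As a function of $p$, $\bar L$ is a thin sum with $(t,t')=(1,2)$, and $\bar R$ is one with $(t,t')=(3,4)$. There are at most $2N^4/2^r$ orbits, so the main term costs $N^{4+o(1)}/2^r$.

**Corrections.** Fix $g=(J,K)\ne0$ and write $A_t^g(x)=A_t(gx)$. Let $u$ consist of $\min(|J|,r)$ bits of $x_1|_J$. Let $v$ consist of $\min(|K|,r)$ bits of $x_2|_K$. Let $w$ be all the other bits of $x$.

The exchange moves $u$ into the third coordinate, which $A_3$ ignores. Thus neither $A_1$ nor $A_3^g$ depends on $u$. Similarly, neither $A_2$ nor $A_4^g$ depends on $v$. Therefore
$$\sum_xA_1A_2A_3^gA_4^g=\sum_w\Big(\sum_uA_2A_4^g\Big)\Big(\sum_vA_1A_3^g\Big).$$
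Fix the active bits in $w$. Since $g$ does not move $p$, the two brackets are thin sums with $(t,t')=(2,4)$ and $(1,3)$, respectively. There are $N^4\varphi(g)$ values of $w$, so this correction costs $N^{4+o(1)}\varphi(g)$.

By (3), all corrections together cost $N^{4+o(1)}/2^r=N^{3.82+o(1)}$. ∎

## 5. Every uniformity

Define the nonincreasing sequence
$$\varepsilon_2=\varepsilon_3=\tfrac16,\qquad \varepsilon_m=16\cdot96^{-2(m-3)}\quad(m\ge4).$$

**Proposition 7.** For each fixed $m\ge2$, $\Phi_{m,\ell}$ has explicit division-free circuits of size $O(2^{(m-\varepsilon_m)\ell})$.

*Proof.* For $m=2$, the form is a product of two sums. For $m=3$, use Strassen's algorithm.

For $m\ge4$ we use induction. Put $a=\lfloor m/2\rfloor$, $b=\lceil m/2\rceil$ and $\delta=\varepsilon_{b+1}$. Since $b+1<m$, we may assume that $\Phi_{j,q}$ has circuits of size $O(2^{(j-\delta)q})$ for all $q$ and all $2\le j\le b+1$. Set
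$$s=\lfloor\ell/2\rfloor,\qquad d=\lceil s/4\rceil,\qquad r=\lfloor\delta s/8\rfloor.$$

Take $C\le\mathbb F_2^s$ of dimension $r$ and minimum weight at least $d$. Let $g$ exchange $x_t|_g$ with $x_{a+t}|_g$ simultaneously for all $t\le a$. Apply Lemma 4 with
$$L=A_1\cdots A_a,\qquad R=A_{a+1}\cdots A_m.$$
Since $r\le d$, there are at most $2\cdot2^{m\ell-r}$ orbits.

**Corrections.** Fix $g\ne0$ and choose $J\subseteq g$ with $|J|=d$. For $t\le a$ put
$$u_t=x_t|_J,\qquad B_t(x)=A_t(x)\,A_{a+t}(gx).$$
The exchange moves $u_t$ into coordinate $a+t$, so $B_t$ does not depend on $u_t$. If $m$ is odd, also put $u_b=x_m|_J$ and $B_b(x)=A_m(gx)$. In that case $g$ does not move $x_m$, so $B_b$ does not depend on $u_b$.

The correction equals $\sum_xB_1\cdots B_b$. After fixing the $m\ell-bd$ bits outside $u_1,\dots,u_b$, it is an instance of $\Phi_{b,d}$. Building and evaluating this instance costs $O(2^{(b-\delta)d})$. All corrections together therefore cost
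$$O(2^{r+m\ell-\delta d})=O(2^{m\ell-\delta s/8}).$$

**Main term.** For $t\le a$ let $v_t$ be the last $r$ bits of $x_t$. These bits are never moved. The orbits thus fall into batches of size $2^{ar}$, obtained by varying $v=(v_1,\dots,v_a)$ while fixing the orbit of the remaining bits.

Let $z$ represent that fixed orbit. Let $T\subseteq C$ contain one element from each coset of the stabilizer of $z$. On this batch,
$$\bar L(v)=\sum_{g\in C}[g\in T]\prod_{t=1}^aA_t(gz,v).$$
Identify $C$ with $\{0,1\}^r$ and regard $g$ as coordinate $a+1$. Absorb $[g\in T]$ into the first factor. The $t$-th factor does not depend on $v_t$. Hence the values $\bar L(v)$ are exactly the partial derivatives of $\Phi_{a+1,r}$ with respect to the entries of its last table.

By induction and Baur–Strassen, the batch costs $O(2^{(a+1-\delta)r})$. This is $O(2^{(1-\delta)r})$ per orbit. The same argument computes $\bar R$, using $\Phi_{b+1,r}$, the last $r$ bits of $x_{a+1},\dots,x_m$, and $T=C$. So the main term costs $O(2^{m\ell-\delta r})$.

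**Total.** Both costs are $O(2^{(m-\delta^2/16)\ell})$. For $m=4$ we have $\delta^2/16=1/576=\varepsilon_4$. For $m\ge5$, the inequality $2b\le m+1$ gives
$$\delta^2/16=16\cdot96^{-4(b-2)}\ge\varepsilon_m.\qquad∎$$

## 6. Cliques in graphs

**Proposition 8.** Given tables $f_{ij}$ on $6000$ variables with domain $\{0,1\}^\ell$, the sum
$$\Psi=\sum_x\prod_{i<j}f_{ij}(x_i,x_j)$$
can be computed with $N^{2000\omega-1+o(1)}$ operations.

We use the *triangle method* of [NP85]. Suppose the variables form three groups, each with $O(T)$ joint values, and every factor involves at most two groups. Then the sum is the trace of a product of three matrices, and it costs $T^{\omega+o(1)}$.

Combine $960$ of the variables into $z=(y_1,y_2,y_3,y_4)$, where each $y_i$ has $240\ell$ bits. Call the other $5040$ variables *ordinary*, and from now on let $x=(x_a)$ denote only these. Every sum we meet has the form
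$$S=\sum_{z,x}E(x)\,e(z)\prod_aF_a(z,x_a),\tag{4}$$
where $E$ is the product of the factors between ordinary variables.

**Lemma 9.** Let $r\in\{3,6\}$ and $p=2000-r/3$. Let a code $C$ of size $N^r$ act on $z$ with at most $2N^{960-r}$ orbits. Partition the ordinary variables into $P,M,Q$, with $|P|=|Q|=p$ and $|M|=1040+2r/3$. Suppose that $F_a=F_a'F_a''$ for $a\in M$.

Define $S_g$ by replacing $F_a(z,x_a)$ in (4) with
$$\begin{cases}F_a(z,x_a)&a\in P,\\ F_a'(z,x_a)\,F_a''(gz,x_a)&a\in M,\\ F_a(gz,x_a)&a\in Q.\end{cases}$$
Then $S_0=S$, and $\sum_{g\in C}S_g$ can be computed with $N^{\omega p+o(1)}$ operations.

*Proof.* For each $x$, apply Lemma 4 in the variable $z$ to
$$L=e\prod_{a\in P}F_a\prod_{a\in M}F_a',\qquad R=\prod_{a\in M}F_a''\prod_{a\in Q}F_a.$$
This gives
$$\sum_{g\in C}S_g=\sum_{O,x}E(x)\,\bar L(O,x_P,x_M)\,\bar R(O,x_M,x_Q).\tag{5}$$

For fixed $O$, the table $\bar L$ is a matrix product with $N^p$ rows, $N^{|M|}$ columns and inner dimension at most $N^r$. Using square blocks of side $N^r$, it costs $N^{p+|M|+(\omega-2)r+o(1)}$.

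Note that $|M|+960-r=p$. Summing over $O$ therefore gives cost $N^{2p+(\omega-2)r+o(1)}$, which is at most $N^{\omega p+o(1)}$ because $r\le p$. The same holds for $\bar R$.

Finally, evaluate (5) by the triangle method with groups $x_P$, $(O,x_M)$ and $x_Q$. Each group has at most $2N^p$ values. ∎

*Proof of Proposition 8.* We apply Lemma 9 twice. In the remaining sums, some bits will have few enough neighbours to be summed out directly.

Initially $\Psi$ has the form (4) with $F_a=\prod_{i=1}^4F_{a,i}(y_i,x_a)$. Fix disjoint sets $M_1,M_2$ of ordinary variables, of sizes $1042$ and $1044$. Let $M_3$ consist of the other $2954$.

**Round 1.** Take $C_1\le\mathbb F_2^{240\ell}$ of dimension $3\ell$ and minimum weight at least $60\ell$. Let $g$ exchange $y_1|_g$ with $y_2|_g$, and $y_3|_g$ with $y_4|_g$. Lemma 4 gives the required bound on the number of orbits. Apply Lemma 9 with
$$r=3,\qquad M=M_1,\qquad F_a'=F_{a,2}F_{a,4},\qquad F_a''=F_{a,1}F_{a,3}.$$
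At cost $N^{1999\omega+o(1)}$, this reduces $\Psi$ to fewer than $N^3$ sums $\Psi_g$ with $g\ne0$.

Fix such a $g$ and choose $J\subseteq g$ with $|J|=60\ell$. The sum $\Psi_g$ has two properties.

1. For every $a$, its $a$-th factor has the form $G_a(y_1,y_2,x_a)\,H_a(y_3,y_4,x_a)$.
2. For $a\in M_1$, this factor depends on neither $y_1|_J$ nor $y_3|_J$. In those positions, $F_{a,1}$ now reads $y_2$ and $F_{a,3}$ now reads $y_4$.

**Round 2.** Take $C_2\le\mathbb F_2^J$ of dimension $6\ell$ and minimum weight at least $15\ell$. Let $g'$ exchange $y_1|_{g'}$ with $y_3|_{g'}$. The orbit bound again follows from Lemma 4. Apply Lemma 9 to $\Psi_g$ with
$$r=6,\qquad M=M_2,\qquad F_a'=H_a,\qquad F_a''=G_a.$$
At cost $N^{1998\omega+o(1)}$, this reduces $\Psi_g$ to fewer than $N^6$ sums $\Psi_{g,g'}$ with $g'\ne0$.

Fix such a $g'$, and let $w$ consist of $15\ell$ bits of $y_1|_{g'}$.

* For $a\in M_2$, the new factor does not depend on $w$. In those positions $G_a$ now reads $y_3$, and $H_a$ never reads $y_1$.
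* For $a\in M_1$, property 2 shows that $g'$ leaves the factor unchanged. It does not depend on $w$ either.

**Eliminating $w$.** In $\Psi_{g,g'}$, the bits $w$ occur only in $e$ and in the factors indexed by $M_3$. Sum the product of these factors over $w$ by brute force, at cost $O(N^{960+2954})=O(N^{3914})$. The result is a table indexed by $x_{M_3}$ and by the other $945\ell$ bits $z'$ of $z$.

Counting $z'$ as $945$ variables, there remain $5985=3\cdot1995$ variables. Divide them into three groups of $1995$, with $z'$ in the first group and $M_3$ inside the first two. This is possible because $945+2954\le3990$. Every factor involves at most two groups, so the triangle method costs $N^{1995\omega+o(1)}$. This dominates $N^{3914}$.

**Total.** The cost is
$$\big(N^{1999\omega}+N^{3+1998\omega}+N^{9+1995\omega}\big)N^{o(1)}.$$
The three exponents fall short of $2000\omega$ by $\omega$, $2\omega-3$ and $5\omega-9$. Each difference is at least $1$, since $\omega\ge2$. ∎

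## 7. Proofs of the theorems

Domains can be padded to powers of two by making one factor vanish on each added value.

**Proof of Theorem 1.** We count ordered $k$-tuples that form cliques and divide by $k!$. Put $m=h+1$ and $q=\lfloor k/m\rfloor$. Enumerate $k-mq$ entries of the tuple, and group the others into $m$ blocks of $q$ entries.

Every set of $h$ positions misses some block $t$. Multiply into $A_t$ the indicator that these positions hold distinct vertices forming an edge. The resulting instance of $\Phi$ has domain size $O(N^q)$ and counts the completions to an ordered clique.

Now apply Proposition 7. Since $\varepsilon_{h+1}=16\cdot9216^{-(h-2)}>\gamma_h$, polylogarithmic factors are absorbed. For $h=3$, apply Proposition 6 instead. ∎

**Proof of Theorem 2.** Put $q=\lfloor k/6000\rfloor$. Enumerate $k-6000q$ entries, and group the others into $6000$ blocks of $q$ entries. Let $f_{ij}$ indicate that blocks $i$ and $j$, together with the enumerated entries, hold distinct and pairwise adjacent vertices. Apply Proposition 8 with domain size $O(N^q)$. ∎

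**Proof of Theorem 3.** Adding a constant number of dummy variables, assume that $n$ is divisible by the number of blocks used below. As in [Wil05, LŁP22], we place the weights in exponents. Let $\lambda=2^{n+1}$. Give a constraint of weight $w$ the value $\lambda^w$ if it is satisfied and $1$ otherwise.

Sum the product of these values over all assignments. The $j$-th base-$\lambda$ digit of the result is the number of assignments of weight $j$. There are no carries, since each count is at most $2^n$. All numbers have $O(nW)$ bits.

For $h\ge3$, split the variables into $h+1$ equal blocks. Each constraint misses a block, so the sum is an instance of $\Phi_{h+1,\,n/(h+1)}$. Proposition 7 gives $T_h$. Proposition 6 gives $T_3$, because $2^{3.82/4}<1.94$.

For $h=2$, use $6000$ equal blocks and apply Proposition 8. ∎

**Limitations.** Our savings tend to zero as $h$ grows, so we obtain no bound for clauses of unbounded width. Theorem 2 gives no improvement for small cliques such as triangles. We have not optimized the constants.

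## Appendix. The permanent

Curticapean [Cur26] recently broke the $2^n$ barrier for the permanent, with a formally verified bound of $O^*(2^{0.999994n})$. His result holds over every commutative ring and gives algebraic branching programs. Over the integers, a few special columns, a cardinality counter and a thin product give a smaller base.

**Theorem 10.** The permanent of an $n\times n$ integer matrix $A$ can be computed with $O(1.99^n)$ arithmetic operations.

*Proof.* Put $k=\lfloor0.009n\rfloor$ and $m=n-k$. Then $\binom nk\le2^{H(0.009)n}\le2^{0.075n}$.

For each $k$-set $R$ of rows, let $p_R$ be the permanent on the rows $R$ and the first $k$ columns. Ryser's formula computes all $p_R$ in $\binom nk2^k\,\mathrm{poly}(n)$ operations. For $y\in\{0,1\}^m$ put $c_i(y)=\sum_jA_{i,k+j}\,y_j$. Laplace expansion and Ryser's formula give
$$\operatorname{per}A=\sum_y(-1)^{m-|y|}\sum_Rp_R\prod_{i\notin R}c_i(y).$$
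With a formal counter $t$,
$$\prod_{i\notin R}c_i=[t^m]\ \prod_{i=1}^n(1+tc_i)\prod_{i\in R}(1+tc_i)^{-1}.$$
So, up to $2^m\mathrm{poly}(n)$ further operations, it suffices to tabulate
$$G_j(y)=\sum_Rp_R\,[t^j]\prod_{i\in R}(1+tc_i(y))^{-1}\qquad(0\le j\le m).$$

Split $y$ into halves $y',y''$ and write $c_i=a_i(y')+b_i(y'')$. The term indexed by $R$ has degree at most $m$ in the $k$ quantities $a_i$ with $i\in R$. It therefore has at most $\binom{m+k}k=\binom nk$ monomials in them. Each coefficient is an explicit polynomial in the $b_i$ with at most $\binom nk$ monomials.

Thus $G_j(y',y'')$ is a matrix product with outer dimensions $\Theta(2^{m/2})$ and inner dimension at most $\binom nk^2\le2^{0.15n}$. The two matrices can be built in $2^{m/2}\binom nk^3\mathrm{poly}(n)=O(2^{0.73n})$ operations. Since $0.32\cdot m/2\ge0.158n$, the product is thin. The total cost is $2^{0.991n+o(n)}=O(1.99^n)$. ∎

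## References

* [ABV15] A. Abboud, A. Backurs, V. Vassilevska Williams. If the current clique algorithms are optimal, so is Valiant's parser. FOCS 2015.
* [ACW16] J. Alman, T. Chan, R. Williams. Polynomial representations of threshold functions and algorithmic applications. FOCS 2016.
* [AFS24] A. Abboud, N. Fischer, Y. Shechter. Faster combinatorial k-clique algorithms. LATIN 2024.
* [AW17] J. Alman, R. Williams. Probabilistic rank and matrix rigidity. STOC 2017.
* [BS83] W. Baur, V. Strassen. The complexity of partial derivatives. Theoret. Comput. Sci. 22, 1983.
* [Cla26] Claude (Anthropic). Preprint refuting the Exponential Time Hypothesis, October 2026.
* [Cro26] Lowered crossover points of Anthropic's subexponential 3-SAT algorithm. arXiv:2610.41622.
* [Cur26] R. Curticapean. Get permanent results faster by counting stars. arXiv:2611.03636.
* [EG04] F. Eisenbrand, F. Grandoni. On the complexity of fixed parameter clique and dominating set. Theoret. Comput. Sci. 326, 2004.
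* [LŁP22] A. Lassota, A. Łukasiewicz, A. Polak. Tight vector bin packing with few small items via fast exact matching in multigraphs. arXiv, March 2022.
* [LVW18] A. Lincoln, V. Vassilevska Williams, R. Williams. Tight hardness for shortest cycles and paths in sparse graphs. SODA 2018.
* [NP85] J. Nešetřil, S. Poljak. On the complexity of the subgraph problem. Comment. Math. Univ. Carolin. 26, 1985.
* [Ope26] OpenAI. The Exponential Time Hypothesis is false. Preprint, October 2026.
* [SSTT16] T. Sakai, K. Seto, S. Tamaki, J. Teruyama. Bounded depth circuits with weighted symmetric gates: satisfiability, lower bounds and compression. MFCS 2016.
* [Str69] V. Strassen. Gaussian elimination is not optimal. Numer. Math. 13, 1969.
* [VXXZ24] V. Vassilevska Williams, Y. Xu, Z. Xu, R. Zhou. New bounds for matrix multiplication: from alpha to omega. SODA 2024.
* [Wil05] R. Williams. A new algorithm for optimal 2-constraint satisfaction and its implications. Theoret. Comput. Sci. 348, 2005.
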